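\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\dd{\mathrm{d}}
\newcommand\pp{\partial}
\newcommand\eps{\varepsilon}
\newcommand\cE{\mathcal{E}}
\newcommand\cR{\mathcal{R}}
\newcommand\cW{\mathcal{W}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}

\begin{document}

\title{Global weak solutions of the reaction-diffusion system for a reversible reaction of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the reaction-diffusion system of a reversible mass-action reaction has a global weak solution, for all stoichiometric coefficients, all positive diffusion constants and all space dimensions. In this generality, the established theory provides only renormalized solutions. The obstacle is that the free energy gives no direct bound for the reaction rate at large concentrations near chemical equilibrium. We remove it by a two-step argument, which resembles the error analysis of a variational splitting scheme. A rough estimate, based on the convexity of the logarithmic energy, separates the concentrations from zero and infinity on parabolic cylinders with small dissipation. A refined estimate then bounds the reaction rate there. Neither estimate depends on the stiffness of the reaction, and together they control the rate point-wise by a maximal function of the dissipation. With a weighted energy inequality, this places the rate in $L^p$ for some $p>1$, so that the equations even hold almost everywhere.
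\end{abstract}

\section{Introduction}

Reversible reactions among diffusing substances are basic building blocks of models in chemical engineering and cell biology. We consider the general reaction
\[
\alpha_1X_1+\dots+\alpha_NX_N\ \rightleftharpoons\ \beta_1X_1+\dots+\beta_NX_N ,
\]
with $\alpha_i,\beta_i\in\{0\}\cup[1,\infty)$ and $\nu:=\beta-\alpha\ne0$. By Fick's law and the law of mass action, the concentrations $u=(u_1,\dots,u_N)$ satisfy
\begin{equation}\label{RD}
\pp_tu_i=D_i\Delta u_i+\nu_i\,r(u),\qquad r(u)=k^+u^\alpha-k^-u^\beta,\qquad u(\cdot,0)=u_0\ge0 .
\end{equation}
Here $u^\alpha=\prod_iu_i^{\alpha_i}$, and $D_i$, $k^\pm$ are positive constants. The domain $\Omega$ is either the $d$-dimensional torus, or a smooth bounded domain in $\mathbb R^d$ with the homogeneous Neumann boundary condition.

Fix a positive vector $u^\infty$ with $r(u^\infty)=0$. The free energy and the chemical potentials are
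\[
\mathcal F(u)=\int_\Omega h(u)\,\dd x,\qquad h(u)=\sum_iu_i(\mu_i-1),\qquad \mu_i=\ln\frac{u_i}{u_i^\infty}.
\]
In the absence of diffusion, one has $u=u_0+\nu R$ for a single scalar $R$, the reaction trajectory \cite{WLLE}. It obeys $\pp_tR=r$, and this is a gradient flow \cite{Mielke}, because
\begin{equation}\label{rate}
r=-\Lambda\,\xi,\qquad \xi(u)=\nu\cdot\mu=\ln\frac{k^-u^\beta}{k^+u^\alpha},\qquad
\Lambda(u)=\int_0^1(k^+u^\alpha)^{1-s}(k^-u^\beta)^s\,\dd s .
\end{equation}
Diffusion decreases the same energy. Hence smooth positive solutions of \eqref{RD} satisfy
\begin{equation}\label{ED}
\mathcal F(u(t))+\int_0^t\!\!\int_\Omega\Big(4\sum_iD_i|\nabla\sqrt{u_i}|^2+\Lambda\xi^2\Big)\le\mathcal F(u_0).
\end{equation}

This law bounds $r$ in $L^1$ on the set where $|\xi|\ge1$. It gives no such bound where $\xi$ is small and $\Lambda$ is large. As a result, it is not clear that the reaction term in \eqref{RD} remains a distribution after the classical solution has ceased to exist.

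\begin{remark}
The global solvability of \eqref{RD} has a long history, surveyed in \cite{Pierre10}. Weak solutions exist once the reaction terms are a priori bounded in $L^1$ \cite{Pierre03}. Duality estimates give such a bound for quadratic reactions \cite{DFPV}, and for higher orders if the $D_i$ are close to each other \cite{CDF}. Global classical solutions are known for quadratic systems \cite{BDD,CGV,FMT,Souplet}, for cubic systems in one dimension \cite{STY}, for special stoichiometry \cite{Laamri}, and for close or large diffusion coefficients \cite{CMT}. Mass dissipation alone does not prevent blow-up for super-quadratic nonlinearities \cite{PS}. The preprint \cite{Kouachi23} announces global existence for a class of super-quadratic reversible reactions; we have not verified that argument and do not use it.
\end{remark}

For general $\alpha$, $\beta$ and $D_i$, the strongest established result is due to Fischer \cite{Fischer15}, who constructed global \emph{renormalized} solutions. In that notion, the reaction term is only tested on sets where $u$ is bounded. A renormalized solution is a weak solution if $r(u)$ is integrable. To our knowledge this integrability, and with it the existence of global weak solutions, has remained open. Recent works on reactions of arbitrary order still use renormalization \cite{HT}, or add a regularizing noise \cite{AKT}.

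In this paper we settle the question for \eqref{RD}. We use the reaction trajectory, as in the convergence analysis of Liu, Wang, Wang and Wise \cite{LWWW} for a splitting scheme for $A+B\rightleftharpoons C$. They first use the monotonicity of the logarithmic terms along the reaction trajectory to get a rough error bound, which needs no control of the size of the nonlinear coefficients. That bound separates the numerical solution from zero and infinity, and the separation makes a refined estimate possible. Our proof has analogous steps for the PDE itself, on a small cylinder, where the ``error'' is the deviation of $u$ from a constant state. Since one trajectory drives all the species, its speed can be read off from the scarcest one. This leads to a bound $|r|\le C\rho^{-2}\min_iu_i$ whenever the mean dissipation at scale $\rho$ is small compared with $\rho^{-2}\min_iu_i$. The same quantity appears in the hypothesis and in the conclusion. Therefore $|r|$ is controlled by a maximal function of the dissipation, whatever the order of the reaction.

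The paper is arranged as follows. Section~\ref{sec:review} reviews the regularized system and some standard tools. The main theorem is stated and proved in Section~\ref{sec:main}. Section~\ref{sec:example} gives an example and a consequence for fast reactions, and Section~\ref{sec:conclusion} contains concluding remarks.

\section{Review of the regularized system}\label{sec:review}

We write
\[
D=\operatorname{diag}(D_i),\qquad S(u)=\sum_iu_i,\qquad q=\max\Big(\sum_i\alpha_i,\sum_i\beta_i\Big).
\]
Square roots and logarithms of vectors are taken component-wise. The symbol $\nabla$ refers to $x$, while $\pp_i=\pp/\pp u_i$, and $\pp_\nu=\sum_i\nu_i\pp_i$ is the derivative along the reaction trajectory.

A species with $\nu_j=0$ solves the heat equation. Such species enter the other equations only through the factor $K(x,t)=\prod_{\nu_j=0}u_j^{\alpha_j}$. If $K\equiv0$, the system is linear. Otherwise $K$ is bounded, and it is smooth and positive on $\overline\Omega\times(0,\infty)$. We delete these species from $u$, $\alpha$ and $\beta$. Thus, in all proofs, \emph{every $\nu_i$ is nonzero} and the reaction rate is $Kr(u)$.

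For $0<\delta\le1$, the regularized system is
\begin{equation}\label{reg}
\pp_tu_i=D_i\Delta u_i+K\nu_ir_\delta(u),\qquad r_\delta=\frac{r}{1+\delta(1+S)^q},\qquad u_i(\cdot,0)=u_{0,i}+\delta .
\end{equation}
By \eqref{rate}, we have $r_\delta=-\Lambda_\delta\xi$, where $\Lambda_\delta>0$ and
\begin{equation}\label{logLip}
|u_i\,\pp_i\ln\Lambda_\delta|\le2q,\qquad |r_\delta|\le C(1+S)^q .
\end{equation}

\begin{thm}[standard; see \cite{Pierre10}]\label{thm:reg}
Let $0\le u_0\in L^\infty(\Omega)^N$. Then \eqref{reg} has a unique global solution, which is smooth and positive on $\overline\Omega\times(0,\infty)$. It satisfies \eqref{ED}, with $K\Lambda_\delta$ in place of $\Lambda$ and $u_0+\delta$ in place of $u_0$. There are $t_*>0$ and $C$, independent of $\delta$, such that $|u|\le C$ for $t\le2t_*$.
\end{thm}

Indeed, $r_\delta$ is bounded and locally Lipschitz, and $\nu_ir_\delta\ge-Cu_i$ on bounded sets. The last assertion follows from the maximum principle, as $|r_\delta|\le|r|$.

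Let $Q_\rho(x,t)=B_\rho(x)\times(t-\rho^2,t]$ and $Q_\rho=Q_\rho(0,0)$. We denote by $\|\cdot\|_{l;s}$ the parabolic H\"older norm of order $l$ on $Q_s$, in which a time derivative counts as two space derivatives. In particular, $\|\cdot\|_{0;s}$ is the maximum norm. For $\frac14\le s\le1$ and $0\le l\le\frac52$, we recall the inequalities \cite{LSU}
\begin{gather}
\|w\|_{L^{2+4/d}(Q_s)}^2\le C\Big(\sup_{-s^2<t\le0}\int_{B_s}|w|^2+\int_{Q_s}|\nabla w|^2\Big),\label{sob}\\
\|w\|_{l;s}\le C\|w\|_{0;s}^{1-2l/5}\,\|w\|_{5/2;s}^{2l/5}.\label{interp}
\end{gather}
We also use the following iteration lemma \cite{Giaquinta}. If $Y\ge0$ is bounded on $[s_1,s_2]$, then
\begin{equation}\label{iter}
Y(s)\le\tfrac12Y(s')+\frac{B}{(s'-s)^k}\ \text{ for all }s<s'
\qquad\Longrightarrow\qquad Y(s_1)\le\frac{C_kB}{(s_2-s_1)^k}.
\end{equation}

\section{Integrability analysis and global existence}\label{sec:main}

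Our main result is the following theorem.

\begin{thm}\label{thm:main}
Let $d\ge1$, and let $\alpha$, $\beta$, $D_i$, $k^\pm$ and $\Omega$ be as in \eqref{RD}. There is $p>1$, depending only on $\alpha$, $\beta$, $D$ and $k^+/k^-$, with the following property. For every nonnegative $u_0\in L^\infty(\Omega)^N$, there is a nonnegative $u\in C([0,\infty);L^p(\Omega))^N$ such that
\[
r(u)\in L^p(\Omega\times(0,T))\qquad\text{for all }T>0,
\]
and
\begin{equation}\label{duhamel}
u_i(t)=e^{tD_i\Delta}u_{0,i}+\nu_i\int_0^te^{(t-s)D_i\Delta}\,r(u(s))\,\dd s .
\end{equation}
In particular, $u$ is a global weak solution of \eqref{RD}. Moreover, $\pp_tu$ and $\nabla^2u$ belong to $L^p(\Omega\times(\tau,T))$ for $0<\tau<T$, the equations hold almost everywhere, and \eqref{ED} holds for all $t>0$.
\end{thm}

In the last statement, $\Lambda\xi^2$ is extended to vanishing concentrations by lower semicontinuity. The proof consists of an $L^p$ bound for $r_\delta(u)$ that is uniform in $\delta$.

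\subsection{Weighted estimate for the energy dissipation}

For a solution of \eqref{reg}, define the dissipation densities
\begin{equation}\label{W}
\cR(u)=\Lambda_\delta(u)\,\xi(u)^2,\qquad \cW=|\nabla\sqrt u|^2+\cR(u).
\end{equation}
We first improve \eqref{ED} by a small power of the concentration. For $\zeta\in\mathbb R^N$, let $|\zeta|_u^2=\sum_i\zeta_i^2/u_i$.

\begin{lem}\label{lem:weight}
There are $\gamma\in(0,\frac12]$, $c>0$ and a smooth function $G$ on $(0,\infty)^N$, bounded on bounded sets, such that
\[
G\ge c(1+S)^{1+\gamma},\qquad G''(\zeta,D\zeta)\ge c(1+S)^\gamma|\zeta|_u^2,\qquad
\pp_\nu G=\omega\,\xi\ \text{ with }\ \omega\ge c(1+S)^\gamma .
\]
\end{lem}

\begin{proof}
Suppose that $\sigma\ge S/2$, and put $\ell_i=\mu_i-\ln\sigma$. Since $s\ln^2s$ is bounded on $(0,2]$, we have
\begin{equation}\label{ell}
\sum_iu_i(1+\ell_i^2)\le C\sigma,\qquad\text{and hence}\qquad
|\ell\cdot\zeta|+\Big|\sum_i\zeta_i\Big|\le C\sqrt\sigma\,|\zeta|_u .
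\end{equation}

\emph{Case 1: $\sum_i\nu_i=0$.} Let $\sigma=1+S$ and
\[
g=h-\sigma\ln\sigma+\sigma=\sum_iu_i\ell_i-\ln\sigma+1,\qquad
G=\sigma^\gamma g+\frac{\sigma^{1+\gamma}}{\gamma(1+\gamma)} .
\]
Then $|g|\le C\sigma$, $\pp_ig=\ell_i$ and $\pp_\nu\sigma=0$. It follows that $\pp_\nu G=\sigma^\gamma\xi$ and
\[
\pp_{ij}G=\sigma^\gamma\Big(\frac{\delta_{ij}}{u_i}+\gamma\,\frac{\ell_i+\ell_j}{\sigma}+\gamma(\gamma-1)\frac g{\sigma^2}\Big).
\]
By \eqref{ell}, $G''(\zeta,D\zeta)\ge\sigma^\gamma(\min_iD_i-C\gamma)|\zeta|_u^2$. All three claims hold for small $\gamma$.

\emph{Case 2: $\sum_i\nu_i\ne0$.} After exchanging the two sides of the reaction and relabeling, we may assume that $n_0:=-\sum_i\nu_i>0$ and $\nu_1<0$. There is a symmetric positive definite matrix $M$ with
\[
\zeta\cdot MD\zeta\ge c|\zeta|^2,\qquad (M\nu)_i<0\quad\text{for all }i .
\]
To see this, take $M_{jj}=1$ and $M_{1j}=M_{j1}=1+|\nu|/|\nu_1|$ for $j\ge2$. Set the other off-diagonal entries to zero, and take $M_{11}$ large.

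For a large constant $h_0$, define $\sigma(u)>1$ by $\sigma\ln\sigma-\sigma=h(u)+h_0$. As $h_0\to\infty$, we have $\inf\sigma\to\infty$. Since $h\ge S\ln S-CS$, we also have $S\le(1+o(1))\sigma$, uniformly in $u$. Thus \eqref{ell} applies, and the constants in the next estimates do not depend on $h_0$. Differentiation gives
\[
\pp_i\sigma=\frac{\mu_i}{\ln\sigma}=1+\frac{\ell_i}{\ln\sigma},\qquad
\pp_{ij}\sigma=\frac1{\ln\sigma}\Big(\frac{\delta_{ij}}{u_i}-\frac{\pp_i\sigma\,\pp_j\sigma}{\sigma}\Big).
\]
We now shift $u$ along the reaction trajectory, and set
\[
U=u+\frac{S-\sigma}{n_0}\,\nu,\qquad G=\frac12\,U\cdot MU,\qquad Z=-\frac{\nu\cdot MU}{n_0}.
\]
We have $n_0Z=(-M\nu)\cdot u+(\nu\cdot M\nu)(\sigma-S)/n_0$. Together with $S\le(1+o(1))\sigma$, this gives $c\sigma\le Z\le C\sigma$. Next,
\[
\pp_\nu U=-\frac{\xi}{n_0\ln\sigma}\,\nu,\qquad \pp_\nu G=\frac{Z}{\ln\sigma}\,\xi,\qquad
U'\zeta=\zeta-\frac{\ell\cdot\zeta}{n_0\ln\sigma}\,\nu .
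\]
By \eqref{ell} and Young's inequality,
\begin{align*}
G''(\zeta,D\zeta)&=U'\zeta\cdot MU'D\zeta+Z\,\sigma''(\zeta,D\zeta)\\
&\ge\Big(c-\frac C{\ln\sigma}\Big)|\zeta|^2+\Big(c-\frac C{\ln\sigma}\Big)\frac{\sigma}{\ln\sigma}\,|\zeta|_u^2 .
\end{align*}
Finally, $\sum_iU_i=\sigma$, so that $G\ge c\sigma^2$. For large $h_0$, the claims hold with $\gamma=\frac12$.
\end{proof}

We differentiate $\int_\Omega G(u)$ along \eqref{reg} and integrate from $t_*$ to $T$. Since $u(t_*)$ is bounded, and $K$ has a positive lower bound for $t_*\le t\le T$, we obtain
\begin{equation}\label{weighted}
\sup_{t_*\le t\le T}\int_\Omega(1+S)^{1+\gamma}+\int_{t_*}^T\!\!\int_\Omega(1+S)^\gamma\,\cW\le C_T,
\end{equation}
with $C_T$ independent of $\delta$.

\subsection{The rescaled problem and its relative energy}\label{sec:local}

The local analysis is carried out in a class of equations that is stable under rescaling. The class also accommodates the factor $K$ and reflection at $\pp\Omega$. A \emph{local solution with parameter $\eta\le\frac12$} is a positive function $u$ on $\overline{Q_1}$, with $\|u\|_{5/2;1}<\infty$, such that
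\begin{equation}\label{local}
J\,\pp_tu_i=D_i\nabla\cdot(A\nabla u_i)+\kappa\,\nu_i\,r(u),\qquad r=-\Lambda\xi .
\end{equation}
The data in \eqref{local} are subject to two conditions.
\begin{itemize}
\item $J=J(x)$ and $\kappa=\kappa(x,t)$ are scalars, and $A=A(x)$ is a symmetric matrix. The maximum norms and Lipschitz constants of $J-1$, $\kappa-1$ and $A-I$ are at most $\eta$.
\item $\xi(u)=\nu\cdot\ln u+\text{const}$, and $\Lambda$ is any positive $C^1$ function with $|u_i\pp_i\ln\Lambda|\le2q$.
\end{itemize}
We define $\cR=\Lambda\xi^2$ and $\cW$ as in \eqref{W}. In Sections~\ref{sec:local}--\ref{sec:refined}, the constants $c$ and $C$ depend only on $d$, $N$, $D$, $\nu$ and $q$. In particular, \emph{they do not depend on the size of $\Lambda$}.

If $Q_\rho(x_0,t_0)\subset Q_1$ and $m>0$, the class is preserved by
\begin{equation}\label{scaling}
u\mapsto m^{-1}u(x_0+\rho x,t_0+\rho^2t),\qquad \Lambda\mapsto\rho^2m^{-1}\Lambda(m\,\cdot),\qquad \xi\mapsto\xi(m\,\cdot).
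\end{equation}
This map multiplies $r$, $\cR$ and $\cW$ by $\rho^2/m$. For a smooth function $B(u)$, the chain rule reads
\begin{equation}\label{chain}
J\pp_tB(u)=\nabla\cdot\Big(\sum_iD_i\,\pp_iB\,A\nabla u_i\Big)-\sum_{i,j}D_i\,\pp_{ij}B\,A\nabla u_i\cdot\nabla u_j+\kappa\,r\,\pp_\nu B .
\end{equation}

We compare $u$ with a constant state $a$, normalized by $\min_ia_i=a_l=1$. Define
\[
y=\sqrt u-\sqrt a,\qquad b_i=\frac{\nu_i}{\sqrt{a_i}},\qquad \lambda=\Lambda(a),\qquad
\cE=\fint_{Q_1}|y|^2+\cR(a).
\]
The quantity $\cE$ measures the error, and $\lambda$ measures the stiffness. The other $a_i$ may be arbitrarily large, but $a_l=1$ ensures that $c\le|b|\le C$. On the set $\{|y|\le\frac12\}$, we have
\begin{equation}\label{near}
\tfrac14\le\frac{u_i}{a_i}\le\tfrac94,\qquad c\lambda\le\Lambda(u)\le C\lambda,\qquad
\xi(u)=\xi(a)+2b\cdot y+O(|y|^2).
\end{equation}

Fix $\chi\in C_c^\infty(\{|y|<\frac12\})$ with $\chi=1$ for $|y|\le\frac14$. We use the modified relative energy
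\[
H(u)=\sum_i\Big(u_i\ln\frac{u_i}{a_i}-u_i+a_i\Big)+\frac{\xi(a)}{\nu_l}\,V(u),\qquad V(u)=(u_l-1)\big(1-\chi(y)\big).
\]
The second term makes $\pp_\nu H$ equal to $\xi(u)$ away from $a$, where $\Lambda(u)$ is not comparable with $\lambda$.

\begin{lem}\label{lem:H}
Let $\iota=2/(d+2)$. There is $\xi_0>0$ such that, if $|\xi(a)|\le\xi_0$, then
\begin{gather}
\tfrac12|y|^2\le H,\qquad H+\sum_iu_i|\pp_iH|^2\le C\big(|y|^2+|y|^{2+\iota}\big),\label{H1}\\
\sqrt{u_iu_j}\,|\pp_{ij}H|\le C,\qquad \sum_{i,j}D_i\,\pp_{ij}H\,A\nabla u_i\cdot\nabla u_j\ge c|\nabla y|^2,\label{H2}\\
|r\,\pp_\nu H+\cR(u)|\le\tfrac12\cR(u)+C\cR(a).\label{H3}
\end{gather}
\end{lem}

\begin{proof}
For $s>0$, we have $s\ln s-s+1\ge(\sqrt s-1)^2$. Both $s\ln s-s+1$ and $s\ln^2s$ are at most $C(\sqrt s-1)^2(1+\ln_+^2s)$. We take $s=u_i/a_i$, and note that $\sqrt s\le1+|y|$. This proves \eqref{H1} for the first sum in $H$, with lower bound $|y|^2$. The Hessian of that sum is $\delta_{ij}/u_i$.

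The function $V$ vanishes for $|y|\le\frac14$, and equals $u_l-1=y_l(y_l+2)$ for $|y|\ge\frac12$. Hence
\[
|V|\le C|y|^2,\qquad \sqrt{u_i}\,|\pp_iV|\le C|y|,\qquad \sqrt{u_iu_j}\,|\pp_{ij}V|\le C .
\]
So \eqref{H1} and \eqref{H2} hold for small $\xi_0$. Finally, $\pp_\nu H=\xi(u)+\xi(a)(\pp_\nu V/\nu_l-1)$. The last factor is bounded, and it vanishes for $|y|\ge\frac12$. By \eqref{near}, the left side of \eqref{H3} is therefore at most $C\sqrt{\cR(u)\cR(a)}$.
\end{proof}

We also fix a smooth nondecreasing function $\psi$, with $\psi(s)=s$ for $s\le\frac1{16}$ and $\psi$ constant for $s\ge\frac18$. By \eqref{H1}, $\psi(H)$ is comparable with $\min(|y|^2,1)$. The function $\psi'(H)$ equals $1$ for $|y|\le c$, and vanishes for $|y|\ge\frac12$.

\subsection{Rough estimate and the separation property}\label{sec:rough}

Throughout this subsection, $u$ is a local solution, $\min_ia_i=1$ and $|\xi(a)|\le\xi_0$. We first show that small dissipation implies a small error. Only the dissipation at large total concentration is needed, which will allow us to use the weight in \eqref{weighted}.

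\begin{lem}\label{lem:small}
Assume that $a=u(0,0)$. Let $\cW^\sharp=\cW\,\mathbf 1_{\{S(u)\ge S(a)/4\}}$ and
\[
\Theta=\fint_{Q_1}\cW^\sharp+\sup_{0<s\le1}\fint_{B_s}\cW^\sharp(\cdot,0).
\]
If $\Theta\le c$, then $\cE\le C\sqrt\Theta$.
\end{lem}

\begin{proof}
By continuity, $\cR(a)\le\Theta$. Let $P=|\sqrt a|\ge1$ and
\[
g=\min(|y|,P/2)+(|y|-2P)_+ .
\]
Then $|y|/4\le g\le|y|$. If $|y|\le P/2$ or $|y|\ge2P$, then $S(u)=|\sqrt u|^2\ge S(a)/4$. Hence $|\nabla g|^2\le\cW^\sharp$. Since $g(0,0)=0$,
\[
\int_{B_1}\psi(H)(\cdot,0)\le C\int_{B_1}g(\cdot,0)\le C\int_{B_1}\frac{|\nabla g(x,0)|}{|x|^{d-1}}\,\dd x\le C\sqrt\Theta .
\]
Let $\varphi\in C_c^\infty(B_1)$ satisfy $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/2}$. We apply \eqref{chain} to $B=\psi(H)$. All terms on the right are supported in $\{|y|\le\frac12\}$, where $\cW=\cW^\sharp$. Lemma~\ref{lem:H} gives
\[
\Big|\frac{\dd}{\dd t}\int J\varphi\,\psi(H)\Big|\le C\int_{B_1}\big(\sqrt{\cW^\sharp}+\cW^\sharp+\cR(a)\big).
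\]
It follows that $\int_{B_{1/2}}\min(|y|^2,1)\le C\sqrt\Theta$ at every time in $(-1,0]$. For small $\Theta$, this implies that $g^2\le C\sqrt\Theta$ on half of $B_{1/2}$. The Poincar\'e inequality then yields
\[
\int_{B_1}g^2\le C\int_{B_1}|\nabla g|^2+C\sqrt\Theta .
\]
Integration in time completes the proof.
\end{proof}

The next estimate uses the reaction term only through its sign, as expressed by \eqref{H3}.

\begin{lem}\label{lem:energy}
Let $X(s)=\sup_{-s^2<t\le0}\int_{B_s}|y|^2+\int_{Q_s}\cW$. If $\cE\le1$, then $X(\frac12)\le C\cE$.
\end{lem}

\begin{proof}
Let $\frac12\le s<s'\le1$. Take a cut-off $\varphi$ that equals $1$ on $Q_s$ and vanishes near the parabolic boundary of $Q_{s'}$. We test \eqref{chain}, for $B=H$, with $\varphi^2$. Lemma~\ref{lem:H} and Young's inequality give
\[
X(s)\le\frac C{(s'-s)^2}\Big(\cE+\int_{Q_{s'}}|y|^{2+\iota}\Big).
\]
By H\"older's inequality and \eqref{sob},
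\[
\int_{Q_{s'}}|y|^{2+\iota}\le\|y\|_{L^2(Q_1)}^{1+\iota}\|y\|_{L^{2+4/d}(Q_{s'})}\le C\sqrt{\cE X(s')} .
\]
Thus $X(s)\le\frac12X(s')+C\cE(s'-s)^{-4}$, and \eqref{iter} applies.
\end{proof}

\begin{lem}\label{lem:decay}
There is $\eps_1>0$, depending only on $d,N,D,\nu,q$, with the following property. If $\eta\le\eps_1$ and $\cE\le\eps_1$, then there are $\theta\in[\eps_1,\frac14]$ and $a'\in(0,\infty)^N$ such that
\begin{equation}\label{decay}
\fint_{Q_\theta}|\sqrt u-\sqrt{a'}|^2+\theta^2\,\cR(a')\le\tfrac18\,\cE .
\end{equation}
\end{lem}

\begin{proof}
Suppose not. Then there is a counterexample for each $\eps_1=1/n$, $n\ge4$, with its own coefficients and its own $\Lambda$, $\xi$ and $a^n$. Write $\cE=\epsilon_n^2$. We have $\epsilon_n>0$, since otherwise $a'=a^n$ satisfies \eqref{decay}. Along a subsequence,
\[
b^n\to b\ne0,\qquad \lambda_n\to\lambda_\infty\in[0,\infty].
\]
We work in $Q_{1/2}$ and omit the index $n$ where possible. Set
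\[
v^n=\frac{2y}{\epsilon_n},\qquad B_i(u)=\psi'(H)\,\frac{u_i-a_i}{\sqrt{a_i}},\qquad \tilde v^n=\frac{B(u)}{\epsilon_n}.
\]
By Lemma~\ref{lem:energy} and \eqref{sob}, both $v^n$ and $\tilde v^n$ are bounded in $L^2_tH^1_x\cap L^{2+4/d}$. Since $|B-2y|\le C|y|^2$, their difference tends to zero in $L^1$, and hence in $L^2$. Let $v$ be their common weak limit, along a further subsequence.

We apply \eqref{chain} to $B_i$. The flux is $2D_iA\nabla y_i+O(|y||\nabla y|)$, and the Hessian term is $O(|\nabla y|^2)$. By \eqref{H3},
\[
r\,\pp_\nu B_i=b_i^n\,\psi'(H)\,r+O\big(\cR(u)+\cR(a)\big).
\]
All three remainders are $O(\epsilon_n^2)$ in $L^1$. Therefore
\begin{equation}\label{lin}
\pp_t(J\tilde v_i^n)=D_i\nabla\cdot(A\nabla v_i^n)+\kappa\,b_i^n\varrho_n+f_i^n+\nabla\cdot F_i^n,\qquad
\varrho_n=\frac{\psi'(H)\,r}{\epsilon_n},
\end{equation}
where $f^n,F^n\to0$ in $L^1$. We use the Aubin--Lions--Simon theorem \cite{Simon}: a sequence bounded in $L^2_tH^1_x$, whose time derivatives are bounded in $L^1_tH^{-k}_x$ for some $k$, is precompact in $L^2$.

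\emph{Case 1: $\lambda_\infty<\infty$.} By \eqref{near} and $\lambda_n\xi(a^n)^2\le\epsilon_n^2$, we have $|\varrho_n|\le C(\sqrt{\lambda_n}+\lambda_n|v^n|)$. Hence $v^n\to v$ in $L^2$, and
\[
|\pp_tv-D\Delta v|\le C'(1+|v|).
\]
Here and below, $C'$ may depend on the sequence, but not on $n$. By repeated use of the interior $L^p$ estimates for the heat equation, $v$ is continuous on $\overline{Q_{1/4}}$. Put $z^n=v(0,0)$.

\emph{Case 2: $\lambda_\infty=\infty$.} By \eqref{near},
\[
b^n\cdot B=\psi'(H)\big(\xi(u)-\xi(a^n)\big)+O(|y|^2).
\]
Also, $\|\psi'(H)\xi(u)\|_{L^2}+|\xi(a^n)|\le C\epsilon_n\lambda_n^{-1/2}$. So $b^n\cdot\tilde v^n\to0$ in $L^1$, and hence in $L^2$. The orthogonal projection onto $(b^n)^\perp$ removes $\varrho_n$ from \eqref{lin}, so the remaining components of $\tilde v^n$ are precompact in $L^2$. Thus $v^n\to v$ in $L^2$, and
\[
b\cdot v=0,\qquad \pp_tv=\Pi D\Pi\,\Delta v,
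\]
where $\Pi$ is the orthogonal projection onto $b^\perp$. The matrix $\Pi D\Pi$ is symmetric and positive definite on $b^\perp$. The system therefore decouples into heat equations, and $v$ is again continuous on $\overline{Q_{1/4}}$. Since $\xi(a^n)/\epsilon_n\to0$ and $b\cdot v(0,0)=0$, we can choose $z^n\to v(0,0)$ with $\xi(a^n)+\epsilon_nb^n\cdot z^n=0$.

In both cases, define $a_i'=a_i^n\exp(\epsilon_nz_i^n/\sqrt{a_i^n})$. Then
\[
\xi(a')=\xi(a^n)+\epsilon_nb^n\cdot z^n,\qquad 2(\sqrt{a'}-\sqrt{a^n})/\epsilon_n\to v(0,0).
\]
We have $\cR(a')\le C'\epsilon_n^2$ in Case~1, and $\cR(a')=0$ in Case~2. For fixed $\theta$, the left side of \eqref{decay}, divided by $\epsilon_n^2$, has upper limit at most
\[
\frac14\fint_{Q_\theta}|v-v(0,0)|^2+C'\theta^2 .
\]
This is less than $\frac18$ for small $\theta$. For large $n$, we obtain a contradiction.
\end{proof}

\begin{prop}[separation]\label{prop:sep}
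If $\eta\le\eps_1$, $|\xi(a)|\le\xi_0/2$ and $\cE\le c$, then $|y|\le C\sqrt\cE$ on $Q_{1/2}$.
\end{prop}

\begin{proof}
Since $\theta\ge\eps_1$, inequality \eqref{decay} implies that $|\sqrt{a'}-\sqrt a|\le C\sqrt\cE$. Fix $z\in Q_{1/2}$. Starting from $a^0=a$ and $\rho_0=\frac12$, we construct states $a^j$ and radii $\rho_j$, with errors
\[
E_j=\fint_{Q_{\rho_j}(z)}|\sqrt u-\sqrt{a^j}|^2+\rho_j^2\,\cR(a^j),\qquad E_0\le C\cE .
\]
Suppose that $m_j:=\min_ia_i^j\ge\frac12$, $|\xi(a^j)|\le\xi_0$ and $E_j\le\eps_1/2$. We rescale by \eqref{scaling} with $\rho=\rho_j$ and $m=m_j$. Lemma~\ref{lem:decay} then provides $a^{j+1}$ and $\rho_{j+1}\le\rho_j/4$ with
\[
E_{j+1}\le E_j/8,\qquad |\sqrt{a^{j+1}}-\sqrt{a^j}|\le C\sqrt{E_j}.
\]
Summation gives $|\sqrt{a^{j+1}}-\sqrt a|\le C\sqrt\cE$, with $C$ independent of $j$. For small $\cE$, this and \eqref{near} recover the three assumptions at step $j+1$. So the induction continues. Since $u$ is continuous and $E_j\to0$, we have $a^j\to u(z)$, which proves the claim.
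\end{proof}

\begin{remark}
Proposition~\ref{prop:sep} does not yet bound $r=-\Lambda\xi$, since $\lambda$ may be arbitrarily large. Its role is that of the rough error estimate in \cite{LWWW}. It keeps the ratios $u_i/a_i$ and $\Lambda(u)/\lambda$ close to $1$, so that the logarithmic terms can be linearized.
\end{remark}

\subsection{Refined estimate for the reaction rate}\label{sec:refined}

We begin with a Schauder estimate that is uniform in the stiffness. Let
\[
\cP W=\pp_tW-D\Delta W+\lambda\,(b\cdot W)\,b .
\]

\begin{lem}\label{lem:schauder}
If $\|W\|_{5/2;1}<\infty$ and $W$ vanishes near the parabolic boundary of $Q_1$, then
\[
\|W\|_{5/2;1}+\|\lambda\,b\cdot W\|_{1/2;1}\le C\|\cP W\|_{1/2;1}.
\]
\end{lem}

\begin{proof}
Extend $W$ by zero to $\mathbb R^d\times(-\infty,0]$, and let $F$ be the even extension of $\cP W$ in time. Continue $W$ to $t>0$ as the solution of $\cP W=F$. Then $\pp_tW$ and $\pp_{x_j}\pp_{x_k}W$ are obtained from $F$ by the Fourier multipliers $\mathrm i\tau\,\Gamma$ and $-\zeta_j\zeta_k\Gamma$, where
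\[
\Gamma(\zeta,\tau)=\big(\mathrm i\tau+|\zeta|^2D+\lambda\,b\otimes b\big)^{-1}.
\]
The matrix $|\zeta|^2D+\lambda\,b\otimes b$ is real and symmetric, and its eigenvalues are at least $c|\zeta|^2$. Hence $|\Gamma|\le C(|\tau|+|\zeta|^2)^{-1}$ for all $\lambda\ge0$. In addition,
\[
\pp_\tau\Gamma=-\mathrm i\,\Gamma^2,\qquad \pp_{\zeta_j}\Gamma=-2\zeta_j\,\Gamma D\Gamma .
\]
By induction, both multipliers satisfy the parabolic Mikhlin bounds of every order, uniformly in $\lambda$ and $b$. Their parabolic dyadic pieces thus have kernels that are uniformly bounded in $L^1$. By the Littlewood--Paley characterization of H\"older spaces, the seminorms of order $\frac12$ of $\pp_tW$ and $\nabla^2W$ are at most $C$ times that of $F$. The lower order norms on $Q_1$ are controlled by these, since $W$ vanishes near the parabolic boundary. The bound for $\lambda\,b\cdot W$ follows from the equation, because $|b|\ge c$.
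\end{proof}

Let $\cL=J^{-1}\nabla\cdot(A\nabla\,\cdot\,)$. For the refined estimate we assume, for all $i$ and $\frac14\le s\le\frac12$, that
\begin{equation}\label{L}
\|(\cL-\Delta)\ln u_i\|_{1/2;s}\le\eta\big(\|\nabla\ln u_i\|_{1/2;s}+\|\nabla^2\ln u_i\|_{1/2;s}\big).
\end{equation}
This condition is trivial away from $\pp\Omega$, where $\cL=\Delta$. Near $\pp\Omega$ it will be checked in Section~\ref{sec:full}.

\begin{prop}\label{prop:refined}
There is $\eps>0$, depending only on $d,N,D,\nu,q$, with the following property. Let $u$ be a local solution satisfying \eqref{L}, and let $\min_ia_i=1$. If $\eta\le\eps$, $|\xi(a)|\le\eps$ and $|y|\le\eps$ on $Q_{1/2}$, then $|r(u)|\le C$ on $Q_{1/4}$.
\end{prop}

\begin{proof}
We use logarithmic variables, in which $\xi$ is linear:
\[
w_i=\sqrt{a_i}\,\ln\frac{u_i}{a_i}+\frac{\xi(a)}{|b|^2}\,b_i,\qquad \xi(u)=b\cdot w,\qquad \varrho:=\lambda\,b\cdot w .
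\]
Then $\|w\|_{0;1/2}\le C\eps$. Equation \eqref{local} becomes $\cP w=f$, where
\[
f_i=D_i(\cL-\Delta)w_i+\frac{D_i}{J\sqrt{a_i}}\,A\nabla w_i\cdot\nabla w_i+e_i\,b_i\,\varrho,\qquad
e_i=1-\frac{\kappa\,a_i\,\Lambda(u)}{J\,u_i\,\lambda}.
\]
Let $Y(s)=\|w\|_{5/2;s}+\|\varrho\|_{1/2;s}$, which is finite, and let $\frac14\le s<s'\le\frac12$. All norms below are taken on $Q_{s'}$. Since $\ln\Lambda$ is Lipschitz in $\ln u$,
\[
\|e\|_0\le C\eps,\qquad \|e\|_{1/2}\le C(\eps+\|w\|_{1/2}).
\]
We solve the equation of the scarcest species, $i=l$, for $\varrho$. As $b_l=\nu_l$ and $\|\nabla w\|_0^2\le C\|w\|_0\|w\|_2$, this gives $\|\varrho\|_0\le C\|w\|_2$. In turn, $\|f\|_0\le C\|w\|_2$. By \eqref{interp},
\[
\|w\|_1\|w\|_{3/2}+\|w\|_{1/2}\|w\|_2\le C\|w\|_0\|w\|_{5/2}.
\]
Together with \eqref{L} and the product rule for H\"older norms, these bounds yield
\[
\|f\|_{1/2}\le C\eps\,Y(s').
\]

Now apply Lemma~\ref{lem:schauder} to $\varphi w$, with a cut-off $\varphi$ as in Lemma~\ref{lem:energy}. The stiff term commutes with multiplication by $\varphi$. Therefore
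\begin{align*}
Y(s)&\le C\|f\|_{1/2}+C(s'-s)^{-3}\big(\|f\|_0+\|w\|_{3/2}\big)\\
&\le C\eps\,Y(s')+C(s'-s)^{-3}\eps^{1/5}\,Y(s')^{4/5}.
\end{align*}
For small $\eps$, Young's inequality gives $Y(s)\le\frac12Y(s')+C\eps(s'-s)^{-15}$. By \eqref{iter}, $Y(\frac14)\le C$. Finally, $|r(u)|\le C|\varrho|$ by \eqref{near}.
\end{proof}

We combine Lemma~\ref{lem:small}, Proposition~\ref{prop:sep} and Proposition~\ref{prop:refined}. They provide $\eps_*>0$, depending only on $d,N,D,\nu,q$, such that every local solution satisfying \eqref{L}, with $a=u(0,0)$ and $\min_ia_i=1$, obeys
\begin{equation}\label{criterion}
\max\big(\eta,\ |\xi(a)|,\ \Theta\big)\le\eps_*\qquad\Longrightarrow\qquad|r(a)|\le C .
\end{equation}

\subsection{Integrability estimate for the full system}\label{sec:full}

Let $u$ solve \eqref{reg}. We extend it to a bounded neighborhood $\widetilde\Omega$ of $\overline\Omega$. On the torus we use periodicity, with $J=1$ and $A=I$.

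In the Neumann case, let $\pi$ be the identity on $\overline\Omega$. Outside, let $\pi(x'+s\mathbf n)=x'-s\mathbf n$, where $x'\in\pp\Omega$, $\mathbf n$ is the outer normal and $s>0$ is small. We replace $u$ and $K$ by $u\circ\pi$ and $K\circ\pi$. In the coordinates $(x',s)$ this is an even reflection. By the Neumann condition, the extended $u$ has finite H\"older norms of order $\frac52$ for positive times. It satisfies
\[
J\pp_tu_i=D_i\nabla\cdot(A\nabla u_i)+JK\nu_ir_\delta(u),\qquad J=|\det\pi'|,\quad A=J\,(\pi'^{\,\mathrm T}\pi')^{-1}.
\]
On $\pp\Omega$, the exterior limit of $\pi'$ is an orthogonal reflection. So $J$ and $A$ are Lipschitz, and they equal $1$ and $I$ on $\overline\Omega$.

Fix $0<2\tau<T$ and $\gamma'\in[0,1]$. Let $\cW_{\gamma'}=(1+S)^{\gamma'}\cW$ on $\widetilde\Omega\times[\tau,T]$, extended by zero. Define
\[
\cM(x,t)=\sup_{\rho>0}\fint_{Q_\rho(x,t)}\cW_{\gamma'}+\sup_{\rho>0}\fint_{B_\rho(x)}\cW_{\gamma'}(\cdot,t).
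\]
The Hardy--Littlewood theorem, applied in space-time and on each time slice, gives
\begin{equation}\label{HL}
|\{\cM>s\}|\le\frac Cs\int_\tau^T\!\!\int_\Omega(1+S)^{\gamma'}\cW,\qquad s>0 .
\end{equation}

\begin{prop}\label{prop:pointwise}
There is $C$, independent of $\delta$ and $k^\pm$, such that
\begin{equation}\label{pointwise}
|r_\delta(u)|\le C(1+S)^{-\gamma'}\cM+C\min_iu_i\qquad\text{in }\Omega\times[2\tau,T].
\end{equation}
\end{prop}

\begin{proof}
Fix a point $z$ in this set. Put
\[
m=\min_iu_i(z),\qquad \cM_0=\big(1+S(u(z))\big)^{-\gamma'}\cM(z).
\]
By continuity, $\cR(u(z))\le\cM_0$. If $|\xi(u(z))|>\eps_*$, then $|r_\delta|\le\cR/\eps_*$ at $z$, and \eqref{pointwise} holds.

Otherwise, we rescale about $z$ by \eqref{scaling}, with this $m$ and a radius $\rho\le\rho_0$. Here $\rho_0\le\sqrt\tau$ is small enough that the cylinder lies in $\widetilde\Omega\times[\tau,T]$. We absorb the number $K(z)$ into $\Lambda$, so that $\kappa=JK/K(z)$. The function $K$ is Lipschitz and lies between two positive constants for $\tau\le t\le T$. By \eqref{logLip}, we obtain a local solution with $\eta=C\rho_0$.

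To check \eqref{L}, consider $F=(\cL-\Delta)\ln u_i$. Before rescaling, $\cL\ln u_i=(\Delta\ln u_i)\circ\pi$. Hence $F$ is continuous, and it vanishes on $\overline\Omega$. Outside $\Omega$, it is a combination of $\nabla^2\ln u_i$ and $\nabla\ln u_i$ with smooth coefficients, and the second order coefficients vanish on $\pp\Omega$. After rescaling, all these coefficients are $O(\rho)$ in $C^1$. This bounds $F$, as well as its H\"older quotients between exterior points. For an exterior point and an interior point, we compare with the point where the segment between them meets $\pp\Omega$, at which $F=0$. Thus \eqref{L} holds with $\eta=C\rho_0$. We fix $\rho_0$ so that $\eta\le\eps_*$.

On the set where $S(u)\ge S(u(z))/4$, we have $\cW\le4(1+S(u(z)))^{-\gamma'}\cW_{\gamma'}$. The rescaled solution therefore satisfies $\Theta\le C_1\rho^2\cM_0/m$. We choose
\[
\rho^2=\min\Big(\rho_0^2,\ \frac{\eps_*m}{C_1\cM_0}\Big).
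\]
Then \eqref{criterion} applies, and it gives $|r_\delta(u(z))|\le Cm/\rho^2\le C\cM_0+Cm$.
\end{proof}

We can now prove the main theorem. Take $\tau=t_*$ and $\gamma'=\gamma$. By \eqref{logLip} and \eqref{pointwise},
\[
|r_\delta(u)|^{1+\gamma/q}\le C(1+S)^\gamma|r_\delta(u)|\le C\cM+C(1+S)^{1+\gamma}\qquad\text{in }\Omega\times[2t_*,T].
\]
By \eqref{weighted} and \eqref{HL}, the right side is bounded in weak $L^1$, uniformly in $\delta$. For $t\le2t_*$, the solution is bounded by Theorem~\ref{thm:reg}. Writing $u^\delta$ for the solution of \eqref{reg}, we arrive at
\begin{equation}\label{Lp}
\sup_{0<\delta\le1}\|Kr_\delta(u^\delta)\|_{L^p(\Omega\times(0,T))}<\infty\qquad\text{for all }T>0,\quad 1<p<1+\frac\gamma q .
\end{equation}

Fix such a $p$. By maximal $L^p$ regularity for the heat equation \cite{LSU}, the functions $u_i^\delta-e^{tD_i\Delta}(u_{0,i}+\delta)$ are bounded in $W_p^{2,1}(\Omega\times(0,T))$. Along a diagonal sequence $\delta\to0$, we thus have $u^\delta\to u\ge0$ almost everywhere in $\Omega\times(0,\infty)$. Since \eqref{Lp} also holds for a larger exponent, Vitali's theorem shows that
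\[
Kr_\delta(u^\delta)\to Kr(u)\qquad\text{in }L^p(\Omega\times(0,T)).
\]
The variation of constants formula then gives $u^\delta\to u$ in $C([0,T];L^p(\Omega))$, together with \eqref{duhamel}. The bounds for $\pp_tu$ and $\nabla^2u$ follow from maximal regularity. The energy inequality passes to the limit by Fatou's lemma and weak lower semicontinuity. Adding the energy inequalities of the deleted species, which solve the heat equation, we obtain \eqref{ED}. The proof of Theorem~\ref{thm:main} is complete. \qed

\begin{remark}
Besides \cite{LWWW}, several ingredients have precedents. Decay of an error by compactness is the classical method of partial regularity \cite{GG}; it was combined with entropy structures for cross-diffusion systems in \cite{BRZ}. A relative entropy whose linear part is cut off at large concentrations appears in the weak-strong uniqueness proof of \cite{Fischer17}. The passage from a local regularity criterion to a global bound, through scaling and maximal functions, follows Vasseur's work on the Navier--Stokes equations \cite{Vasseur}. Quadratic forms like the one in Lemma~\ref{lem:weight} are familiar for reactions of one sign \cite{Kouachi01}. The new point is that criterion \eqref{criterion} is uniform both in the stiffness and in the ratios of the concentrations.
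\end{remark}

\section{An example and the fast reaction regime}\label{sec:example}

Consider the reaction $X_1+2X_2\rightleftharpoons X_3+2X_4$ in three dimensions, for which
\[
r(u)=k^+u_1u_2^2-k^-u_3u_4^2 .
\]
For arbitrary diffusion constants, the duality method \cite{CDF} bounds $u$ in $L^{2+\epsilon}$ for some small $\epsilon>0$. This does not make either monomial integrable. Theorem~\ref{thm:main} gives a global solution for which their difference lies in $L^p$. The proof never estimates the two monomials separately.

Because the constant in \eqref{pointwise} does not depend on $k^\pm$, one bound persists when the reaction becomes arbitrarily fast.

\begin{cor}
Replace $k^\pm$ by $k^\pm/\epsilon$ in \eqref{RD}, and let $0<t_1<T$. The solution constructed above satisfies
\[
\Big|\Big\{(x,t)\in\Omega\times(t_1,T):\ \epsilon^{-1}|k^+u^\alpha-k^-u^\beta|>s\Big\}\Big|\le\frac Cs\qquad\text{for all }s>0,
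\]
where $C$ is independent of $\epsilon>0$.
\end{cor}

\begin{proof}
The free energy does not depend on $\epsilon$. So the energy inequality bounds $\cW$ and $S$ in $L^1(\Omega\times(t_1/2,T))$, uniformly in $\epsilon$ and $\delta$. Apply \eqref{HL} and \eqref{pointwise} with $\gamma'=0$ and $\tau=t_1/2$. The resulting bound passes to the limit $\delta\to0$ by Fatou's lemma.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that the system \eqref{RD} has a global weak solution with reaction rate in $L^p$, without any restriction on the order of the reaction, the diffusion constants or the dimension. The convexity of the free energy gives a rough estimate and a local separation property. A refined estimate for the linearized system then bounds the rate by a maximal function of the dissipation, and a weighted energy inequality turns this into integrability.

The theorem does not assert that the solution is bounded or unique, nor that every renormalized solution is a weak solution. The proof also relies on there being a single reaction trajectory, through the lower bound $|b|\ge c$. In a network of reactions, the scarcest species need not be changed by a given reaction, and that case is not covered here.

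\end{document}
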